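\documentclass[a4paper,11pt,leqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Sch}{{\rm (Sch)}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}

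\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\title{On the Hom-form of the Neukirch-Uchida theorem\\ for arithmetic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the absolute Hom-form of Grothendieck's anabelian conjecture for all curves $\Spec \cO_{F,S}$ on which $2$ is invertible, assuming the weak $2$-adic Schanuel conjecture, a proof of which has recently been announced. The set $S$ may be finite, and the homomorphisms need not respect the cyclotomic character. There are two steps. The first is unconditional: it is a local-global principle for $H^2$ of subgroups of $G_{F,S}$ with few generators, and it removes the class group obstruction to Neukirch's argument. In the second, a count of transcendence degrees takes the place of the Chebotarev density theorem.
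\end{abstract}

\section{Introduction}

The purpose of this paper is to determine the open homomorphisms into the fundamental group $G_{F,S}$ of an arithmetic curve $\Spec \cO_{F,S}$, where $S$ is allowed to be finite. If $S$ is the set of all primes, isomorphisms are described by the theorem of Neukirch and Uchida \cite{Ne}, \cite{Uc1}. The corresponding statement for open homomorphisms was conjectured by Uchida \cite{Uc2}, reduced by Hoshi \cite{Ho} to compatibility with the cyclotomic character, and proven in the preprint \cite{OAI}. Much less is known for restricted ramification. Ivanov \cite{Iv2} recovered the field from the group for stable sets $S$, under some further hypotheses, and Shimizu \cite{Sh1}, \cite{Sh2} treated isomorphisms under conditions which require positive upper density. The case of finite $S$ is the analogue of Tamagawa's theorem \cite{Ta} on affine curves over finite fields. Here we know of no proof in the literature, even for isomorphisms.

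Our main result depends on the weak $p$-adic Schanuel conjecture (\cite{CM} Conjecture 3.10):
\begin{itemize}
\item[$\Sch_p$] If the $p$-adic logarithms of $\alpha_1, \dots, \alpha_t \in \Qb^{\times}$ are linearly independent over $\bQ$, then they are algebraically independent over $\bQ$.
\end{itemize}
A proof for all $p$ was announced by OpenAI in 2026; see the introduction and Section 3 of \cite{Sh3}. We have not checked that proof and, as in \cite{Sh3}, we carry $\Sch_p$ as an explicit hypothesis. It enters only through Lemma \ref{lm:log}.

\begin{thm}\label{thm:main}
Assume $\Sch_2$. Let $F$ be a number field, $S \supseteq S_2 \cup S_{\infty}$ any set of primes of $F$, finite or not, and $Y = \Spec \cO_{F,S}$. Let $X$ be a normal integral noetherian scheme whose function field is a finitely generated extension of $\bQ$. Then the natural map
\[ \Hom(X,Y) \longrightarrow \Hom^{\rm open}(\pi_1(X), \pi_1(Y)) / \Inn(\pi_1(Y)) \]
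is bijective.
\end{thm}

In particular, $X$ can be $\Spec \cO_{K,T}$ for any number field $K$ and any set of primes $T$. The statement is absolute: there is no base over which the homomorphisms are required to be compatible, and no condition on their kernels. For example, the only open homomorphisms $G_K \to G_{\bQ,\{2,\infty\}}$ are the conjugates of the restriction map. We do not know whether $2$ can be replaced by an odd prime (cf. Remarks \ref{rems:final}). For isomorphisms it can.

\begin{cor}\label{cor:isom}
Assume $\Sch_p$. Let $K,F$ be number fields with sets of primes $T \supseteq S_{\infty}$ and $S \supseteq S_p \cup S_{\infty}$. If $p$ is odd, assume also $T \supseteq S_p$. Then every isomorphism $G_{K,T} \to G_{F,S}$ is induced by a unique isomorphism $F_S \to K_T$, and this maps $F$ onto $K$ and $S$ onto $T$.
\end{cor}

The first step of the proof concerns the boundary $S$. Neukirch locates decomposition groups by means of the local-global principle for the Brauer group. For finite $S$ this principle fails, the obstruction being $\Sha^2(G_{F,S},\mu_p) \cong \Cl_S(F)/p$; this difficulty is the subject of \cite{Iv1}. We show, with no unproven hypothesis, that the obstruction disappears on every subgroup with few generators.

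\begin{thm}\label{thm:hasse}
Let $F$ be a totally imaginary number field containing $\mu_p$, and $S \supseteq S_p \cup S_{\infty}$ a finite set of primes. Let $G$ be $G_{F,S}$ or its maximal pro-$p$ quotient, and $H \subseteq G$ a closed subgroup with $\dim H^1(H,\bF_p) \leq r_2(F)$. Then the restriction map
\[ H^2(H,\bF_p) \longrightarrow \prod_{\bar{w} | S_f} H^2(H \cap D_{\bar{w}}, \bF_p) \]
is injective.
\end{thm}

Since $F$ can be enlarged inside the fixed field of $H$, this applies to all finitely generated closed subgroups of infinite index. The idea comes from three-manifolds. If a class in $\Sha^2$ survives on $H$, then $H$ behaves like a closed surface which is not homologous to the boundary. Having few generators, it becomes disjoint from one of its translates in a covering of degree $p$. Two disjoint surfaces of this kind produce an infinite unramified abelian extension of a number field, which is absurd. The model for this argument is the singularity obstruction to splittings of discrete groups (cf. Niblo \cite{Ni}). The estimate which gives disjointness is adapted from the work of Peterson and Thom \cite{PT} on $\ell^2$-cocycles.

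For the second step no Frobenius elements are available, so we compare $\bZ_p$-extensions instead. The additive characters which a homomorphism pulls back from $F$ to $K$ are annihilated by a matrix of logarithms of units on the side of $K$. If the two sides were unrelated, this matrix would be generic, and describing the characters would take many parameters. Theorem \ref{thm:hasse} and local duality show that fewer suffice (Proposition \ref{prop:key}). The use of $\Sch_p$ to make unit logarithms generic goes back at least to \cite{CM}. Shimizu \cite{Sh3}, following Takahashi, applies it to Frobenius elements to prove a pro-$p$ Neukirch-Uchida theorem without restriction on the ramification. Our Lemma \ref{lm:stab} is the rank argument of \cite{Iv2} Proposition 4.4(a). The enlargement of the source in Lemma \ref{lm:germs} and the final compactness argument have counterparts in \cite{OAI}.

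\subsection*{Notation}

Number fields are subfields of $\Qb$, and we fix a prime $p$ and an embedding $\Qb \subseteq \bC_p$. We write $G_{M/L}$ for the Galois group of $M/L$ and $G_L$ for $G_{\Qb/L}$. The maximal extension of $L$ unramified outside $S$ is $L_S$, its group is $G_{L,S}$, and $L_S(p)$, $G_{L,S}(p)$ are the pro-$p$ versions. The sets of primes above $p$ and $\infty$ are $S_p$ and $S_{\infty}$, and $S_f = S \smallsetminus S_{\infty}$. The decomposition group of a prime $\bar{w}$ is $D_{\bar{w}}$. Homomorphisms and cocycles are continuous, and a homomorphism is \emph{open} if its image is open. For a pro-$p$ group $H$ we put $d(H) = \dim H^1(H,\bF_p)$. For a profinite space $E$, the space of locally constant functions $E \to \bF_p$ is $C(E)$, and $\bF_p[[E]]$, $\bZ_p[[E]]$ are the free profinite modules on $E$.

\subsection*{An outline of the paper}

Section \ref{sec:recall} collects what we need on global duality and on logarithms. Theorem \ref{thm:hasse} is proven in Section \ref{sec:boundary}, which does not use $\Sch_p$. In Section \ref{sec:anab} we prove a more general form of the main result, Theorem \ref{thm:general}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:isom} from it.

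\section{Duality and logarithms}\label{sec:recall}

Call $(F,S)$ a \emph{standard pair} if $F$ is totally imaginary, $\mu_p \subseteq F$, and $S \supseteq S_p \cup S_{\infty}$ is finite. Put $G = G_{F,S}(p)$. Every open subgroup of $G$ is again the group of a standard pair. For a $G$-module $A$ let $\Sha^i(G,A)$ be the kernel of $H^i(G,A) \to \prod_{w \in S_f} H^i(G_{F_w},A)$, and put $A' = \Hom(A,\mu_{p^{\infty}})$.

\begin{thm}[\cite{NSW} 8.3.18, 8.3.20, 10.4.8, 8.6.7]\label{thm:PT}
Let $(F,S)$ be a standard pair.
\begin{itemize}
\item[(i)] The group $G$ is finitely generated and of cohomological dimension $\leq 2$, hence torsion-free. For discrete $p$-primary $G$-modules $A$, inflation $H^i(G,A) \to H^i(G_{F,S},A)$ is bijective.
\item[(ii)] For finite $p$-primary $G$-modules $A$, the groups $\Sha^1(G,A)$ and $\Sha^2(G,A')$ are Pontryagin dual, functorially in $A$.
\end{itemize}
\end{thm}

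Part (ii) remains true if $A$ is the limit of a countable inverse system of such modules. Indeed, $H^1$ commutes with this limit (\cite{NSW} 2.7.6), $H^2$ commutes with the direct limit defining $A'$, and $S$ is finite.

For a number field $L$ let $\lambda_L \colon G_L \to \Delta_L$ be the maximal torsion-free abelian pro-$p$ quotient. It is unramified outside $p$, and by \cite{NSW} 10.3.20
\begin{equation}\label{eq:rank}
r_2(L) + 1 \leq \rk_{\bZ_p} \Delta_L \leq [L:\bQ].
\end{equation}
Let $\rec \colon (\cO_L \otimes \bZ_p)^{\times} \to G_L^{\rm ab}$ be the reciprocity map. For $x \in \Hom(G_L,\bC_p)$ we have $x(\rec u) = \sum_{\iota} a_{\iota}(x) \log_p \iota(u)$ with unique coefficients $a_{\iota}(x) \in \bC_p$, where $\iota$ runs over the embeddings $L \to \Qb$. By class field theory, $x \mapsto (a_{\iota}(x))$ is an isomorphism onto the space of vectors with $\sum_{\iota} a_{\iota} \log_p \iota(\epsilon) = 0$ for all $\epsilon \in \cO_L^{\times}$ (cf. \cite{Sh3} Lemma 2.4). The coefficient $a_{\iota}(x)$ is a linear function of the restriction of $x$ to a decomposition group of the prime induced by $\iota$.

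We need a twisted version. Let $L'/L$ be a finite abelian extension in which all archimedean primes split completely, and $\chi \neq 1$ a character of $G_{L'/L}$. Put
\[ X(L,\chi) = \{ x \in \Hom(G_{L'},\bC_p) \colon x(ghg^{-1}) = \chi(g)x(h) \text{ for all } g \in G_L,\ h \in G_{L'} \}. \]
Choose representatives $g_1, \dots, g_n$ of $G_{\bQ}/G_L$, put $\iota_i = g_i|_{L'}$, and define
\[ \ell_i(u) = \sum_{\gamma \in G_{L'/L}} \chi(\gamma)^{-1} \log_p \iota_i(\gamma u) \qquad (u \in (\cO_{L'} \otimes \bZ_p)^{\times}). \]
Let $\cE = \Qb \otimes_{\bZ} \cO_{\Qb}^{\times}$, with $G_{\bQ}$ acting on the second factor, and let $\Log \colon \cE \to \bC_p$ be the $\Qb$-linear extension of $\log_p$. Let $E(L,\chi)$ be the $\chi$-eigenspace of $\Qb \otimes \cO_{L'}^{\times} \subseteq \cE$.

\begin{lm}\label{lm:cft}
We have $\dim E(L,\chi) = r_1(L) + r_2(L)$. Each $x \in X(L,\chi)$ satisfies $x \circ \rec = \sum_i a_{\iota_i}(x) \ell_i$, and $x \mapsto (a_{\iota_i}(x))_i$ identifies $X(L,\chi)$ with
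\[ \Big\{ a \in \bC_p^n \colon \sum\nolimits_i a_i \Log(g_i \eta) = 0 \text{ for all } \eta \in E(L,\chi) \Big\}. \]
\end{lm}

\begin{proof}
The dimension is given by the equivariant unit theorem, as $G_{L'/L}$ acts freely on the archimedean primes of $L'$. The equivariance of $\rec$ shows that $x \in \Hom(G_{L'},\bC_p)$ lies in $X(L,\chi)$ if and only if $a_{\iota\gamma}(x) = \chi(\gamma)^{-1} a_{\iota}(x)$ for all $\iota$ and $\gamma$. Finally, for a global unit $\epsilon$ we have $\ell_i(\epsilon) = \Log(g_i \eta)$ with $\eta = \sum_{\gamma} \chi(\gamma)^{-1} \otimes \gamma\epsilon$, and these elements $\eta$ span $E(L,\chi)$.
\end{proof}

\begin{lm}\label{lm:log}
Assume $\Sch_p$. Then $\Log$ maps $\Qb$-linearly independent families in $\cE$ to algebraically independent families.
\end{lm}

\begin{proof}
A finite family consists of $\Qb$-linear combinations of multiplicatively independent units $\epsilon_1, \dots, \epsilon_t$. A unit with logarithm zero is a root of unity, so the $\log_p \epsilon_i$ are linearly independent over $\bQ$, and hence algebraically independent. Independent linear forms in them, with algebraic coefficients, are algebraically independent too.
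\end{proof}

\begin{lm}\label{lm:count}
Let $\Lambda$ be an $s \times n$ matrix over $\bC_p$ whose entries are algebraically independent over a subfield $k$. Let $W \subseteq \bC_p^n$ be a subspace of dimension $r$ with $\Lambda W = 0$. If $W$ has a basis with coordinates in an extension $k'/k$ of transcendence degree $\leq q$, then $rs \leq q$.
\end{lm}

\begin{proof}
The rows of $\Lambda$ lie in $W^{\perp}$, which has dimension $n-r$ and is defined over $k'$. Thus the entries of $\Lambda$ have transcendence degree $\leq s(n-r)$ over $k'$, and so $sn \leq q + s(n-r)$.
\end{proof}

\section{A local-global principle at the boundary}\label{sec:boundary}

We first show that $\Sha^2$ cannot survive on two subgroups which are disjoint up to conjugation. Then we apply this to a subgroup with few generators and one of its conjugates.

\subsection{Some technical preparations}

\begin{lm}\label{lm:singular}
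Let $(F,S)$ be a standard pair, $G = G_{F,S}(p)$, and $H \subseteq G$ a closed subgroup with $d(H) \leq r_2(F)$. Then there is an open normal subgroup of index $p$ in $G$ which contains $H$ and every $g \in G$ with $H \cap gHg^{-1} \neq 1$.
\end{lm}

\begin{proof}
Suppose not. As $G$ is a finitely generated pro-$p$ group, it is then generated by $H$ and finitely many elements $g_1, \dots, g_t$, for each of which there are $h_i, h_i' \in H \smallsetminus \{1\}$ with $h_i g_i = g_i h_i'$. Let $U \subseteq G$ be an open normal subgroup of index $N$, and put $A = \bF_p[G/U]$. By Shapiro's lemma and \eqref{eq:rank},
\[ \dim Z^1(G,A) = d(U) + N - 1 \geq (r_2(F) + 1) N. \]
On the other hand $\dim Z^1(H,A) \leq d(H) N$. A cocycle $y$ vanishing on $H$ is determined by the values $y(g_i)$, and $h_i y(g_i) = y(h_i g_i) = y(g_i h_i') = y(g_i)$. The invariants of $h_i$ in $A$ have dimension $N/o_i$, where $o_i$ is the order of $h_i$ in $G/U$. Therefore
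\[ r_2(F) + 1 \leq d(H) + \sum\nolimits_i 1/o_i. \]
Since $G$ is torsion-free, all $o_i$ tend to infinity as $U$ shrinks. This contradicts $d(H) \leq r_2(F)$.
\end{proof}

\begin{lm}\label{lm:acyclic}
Let $P$ be a torsion-free pro-$p$ group, and let $E_1,E_2$ be profinite $P$-spaces such that $P$ acts freely on $E_1 \times E_2$. Let $a_i \colon P \to A_i = \bF_p[[E_i]]$ be cocycles, and let $P$ act on the space $A_i$ by $g \ast x = gx + a_i(g)$. Then
\[ H^1\big(P, (C(A_1)/\bF_p) \otimes (C(A_2)/\bF_p)\big) = 0. \]
\end{lm}

\begin{proof}
We filter the functions by their degree. Let $(E,A)$ be one of the pairs $(E_i,A_i)$. For $x \in A$ and $f \in C(A)$ put $\partial_x f(y) = f(y+x) - f(y)$, and let $C_k \subseteq C(A)$ consist of the functions killed by all products of $k+1$ operators $\partial_x$. These subspaces are stable under the action $\ast$, and $C_0 = \bF_p$. For $f \in C_k$ and $e_1, \dots, e_k \in E$ the function $\partial_{e_1} \cdots \partial_{e_k} f$ is a constant. It is symmetric in the $e_j$, and it vanishes if $p$ of them coincide, because $\partial_e^p = 0$. We obtain an equivariant map
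\begin{equation}\label{eq:graded}
C_k/C_{k-1} \longrightarrow \{ \text{functions in } C(E^{(k)}) \text{ vanishing on } E^{(k)}_0 \},
\end{equation}
where $E^{(k)}$ is the $k$-th symmetric power of $E$, and $E^{(k)}_0$ is the closed subset where $p$ entries coincide.

If $E$ is a finite set, then $C(A)$ has the basis of monomials $\prod_e X_e^{k_e}$ with $0 \leq k_e < p$, and those of degree $\leq k$ span $C_k$. The map \eqref{eq:graded} sends a monomial of degree $k$ to $\prod_e k_e!$ times the characteristic function of the corresponding point. So \eqref{eq:graded} is bijective and the $C_k$ exhaust $C(A)$. Both facts follow for profinite $E$ by taking the direct limit over its finite quotient sets.

Consequently, the module in the lemma is a union of successive extensions of modules of the following kind: functions in $C(T)$ vanishing on a closed $P$-stable subset, where $T = E_1^{(k)} \times E_2^{(l)}$ and $k,l \geq 1$. If $g \in P$ fixes a point of $T$, then $g^{k!\,l!}$ fixes a point of $E_1 \times E_2$, so $g = 1$. Thus $P$ acts freely on $T$, and $T \cong P \times (P \backslash T)$ as a $P$-space (\cite{RZ} Lemma 5.6.5). These modules are therefore coinduced, and their $H^1$ vanishes.
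\end{proof}

The next lemma ensures that images of local Galois groups have infinite index. Let $\Omega_n$ be the maximal unramified abelian extension of $\bQ(\mu_{p^n})$ of degree prime to $p$, and $\Omega = \bigcup_n \Omega_n$. Then $\Omega/\bQ$ is a solvable Galois extension, unramified outside $p$ and $\infty$.

\begin{lm}\label{lm:notlocal}
No open subgroup of $G_{\Omega/\bQ}$ is a pro-$p$ group, or a quotient of the absolute Galois group of a finite extension of $\bQ_p$.
\end{lm}

\begin{proof}
The group $B = G_{\Omega/\bQ(\mu_{p^{\infty}})}$ is abelian of order prime to $p$, and it surjects onto each $B_n = G_{\Omega_n/\bQ(\mu_{p^n})}$. The logarithm of the relative class number of $\bQ(\mu_{p^n})$ is asymptotic to $\frac14 (p-1)p^{n-1} \log p^n$ (\cite{Wa} Theorem 4.20). The exponent of $p$ in the class number is $O(p^n)$ (\cite{Wa} Theorem 13.13). Hence
\begin{equation}\label{eq:growth}
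p^{-n} \log |B_n| \longrightarrow \infty .
\end{equation}
In particular $B$ is infinite, which gives the first claim.

Suppose that an open subgroup $V$ is a quotient of the absolute Galois group of a $p$-adic field. After shrinking $V$ we may assume that it fixes $\mu_{p^2}$. Let $q$ be the size of the residue field, and $V_1 \subseteq B$ the commutator subgroup of $V$. By class field theory the prime-to-$p$ part of $V/V_1$ is finite, so $V_1$ is open in $B$. Now $V_1$ lies in the image of inertia and meets the image of wild inertia trivially. So it is procyclic, and a Frobenius lift $\phi \in V$ acts on it by the $q$-th power. As $\phi^{p^n}$ fixes $\mu_{p^n}$, it acts trivially on $B_n$. The image of $V_1$ in $B_n$ is thus cyclic and killed by $q^{p^n} - 1$. We get $|B_n| \leq (B:V_1)\, q^{p^n}$, contradicting \eqref{eq:growth}.
\end{proof}

\subsection{Disjoint subgroups}

\begin{prop}\label{prop:disjoint}
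Let $P$ be the group $G_{F,S}(p)$ of a standard pair. Let $H_1,H_2 \subseteq P$ be closed subgroups with $H_1 \cap gH_2g^{-1} = 1$ for all $g \in P$. Then at least one of the two restriction maps $\Sha^2(P,\bF_p) \to H^2(H_i,\bF_p)$ is zero.
\end{prop}

\begin{proof}
Suppose that both are non-zero. Identify $\mu_p$ with $\bF_p$, and put $E_i = P/H_i$ and $A_i = \bF_p[[E_i]]$. Then $P$ acts freely on $E_1 \times E_2$, and $A_i' = C(E_i)$. By Shapiro's lemma, the inclusion of the constants induces a non-zero map $\Sha^2(P,\bF_p) \to \Sha^2(P,A_i')$. This inclusion is dual to the augmentation $\varepsilon \colon A_i \to \bF_p$. So by Theorem \ref{thm:PT}(ii) there are cocycles $a_i \colon P \to A_i$, with classes in $\Sha^1(P,A_i)$, such that the homomorphisms
\[ c_i = \varepsilon \circ a_i \colon P \longrightarrow \bF_p \]
are non-zero.

We now pass to characteristic zero. Let $P$ act on the space $A_i$ by $\ast$, as in Lemma \ref{lm:acyclic}. Let $R_i = \bZ_p[[A_i]]$ be the resulting permutation module, and $I_i$ the kernel of its augmentation $R_i \to \bZ_p$. Consider the cocycle
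\[ \alpha \colon P \to I_1, \qquad \alpha(g) = g[0] - [0] = [a_1(g)] - [0]. \]
Since $a_1$ is locally a coboundary, each decomposition group at $S_f$ has a fixed point $x \in A_1$ under $\ast$. On this group $\alpha$ is the coboundary of $[0] - [x] \in I_1$. Hence $\alpha$ defines a class in $\Sha^1(P,I_1)$.

The augmentation of $R_2$ gives an exact sequence
\[ 0 \longrightarrow N \longrightarrow I_1 \hot R_2 \longrightarrow I_1 \longrightarrow 0, \qquad N = I_1 \hot I_2 . \]
The module $N$ is torsion-free, so $N'$ is divisible. Its $p$-torsion is $(C(A_1)/\bF_p) \otimes (C(A_2)/\bF_p)$. Lemma \ref{lm:acyclic} therefore gives $H^1(P,N') = 0$, and $\Sha^2(P,I_1') \to \Sha^2(P,(I_1 \hot R_2)')$ is injective. By duality, $\alpha$ lifts to a class $\tilde{\alpha} \in \Sha^1(P, I_1 \hot R_2)$.

A group is not the union of two proper subgroups, so there is $g_0 \in P$ with $c_1(g_0) \neq 0$ and $c_2(g_0) \neq 0$. Choose primitive $p$-th roots of unity $\zeta_1,\zeta_2$ such that the character $\tau = \zeta_1^{c_1} \zeta_2^{c_2}$ of $P$ satisfies $\tau(g_0) = 1$. Put $\cO = \bZ_p[\zeta_1]$ and $\pi = \zeta_1 - 1$. The rule $[x] \otimes [y] \mapsto \zeta_1^{\varepsilon(x)} \zeta_2^{\varepsilon(y)}$ defines a map of $P$-modules
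\[ \theta \colon I_1 \hot R_2 \longrightarrow \pi\cO(\tau), \]
where $P$ acts on the target through $\tau$. Let $z$ be a cocycle representing $\theta(\tilde{\alpha}) \in \Sha^1(P,\pi\cO(\tau))$. Since $\zeta_2 \equiv 1 \bmod \pi$, the reduction of $\theta$ modulo $\pi^2$ factors through $I_1$. As $P$ acts trivially on $\pi\cO/\pi^2\cO$, it follows that
\[ z(g) \equiv \zeta_1^{c_1(g)} - 1 \equiv c_1(g)\,\pi \mod \pi^2 \qquad (g \in P). \]
In particular $z(g_0) \neq 0$.

But on the open subgroup $\ker\tau$, the cocycle $z$ is a homomorphism to a torsion-free group which vanishes on all decomposition groups at $S_f$. It factors through the class group of the fixed field of $\ker \tau$, so it is zero. Since $g_0 \in \ker\tau$, this is a contradiction.
\end{proof}

\subsection{Subgroups with few generators}

\begin{prop}\label{prop:sha}
Let $(F,S)$ be a standard pair, $G = G_{F,S}(p)$, and $H \subseteq G$ a closed subgroup with $d(H) \leq r_2(F)$. Then the restriction map $\Sha^2(G,\bF_p) \to H^2(H,\bF_p)$ is zero.
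\end{prop}

\begin{proof}
Let $P$ be the subgroup of index $p$ given by Lemma \ref{lm:singular}, and choose $s \in G \smallsetminus P$. For $g \in P$ we have $gs \notin P$, so $H \cap g(sHs^{-1})g^{-1} = 1$. By Proposition \ref{prop:disjoint}, the group $\Sha^2(P,\bF_p)$ restricts to zero on $H$ or on $sHs^{-1}$. The two assertions are equivalent, because conjugation by $s$ preserves $\Sha^2(P,\bF_p)$. Finally, restriction maps $\Sha^2(G,\bF_p)$ into $\Sha^2(P,\bF_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
Let $\beta \in H^2(H,\bF_p)$ vanish on every $H \cap D_{\bar{w}}$. Extend it to a class $\beta_0$ on an open subgroup $U_0 \supseteq H$. For each $\bar{w}$ there is an open subgroup $U$ between $H$ and $U_0$ such that $\beta_0$ vanishes on $U \cap D_{\bar{w}}$. The same $U$ works for the whole $U$-orbit of $\bar{w}$, which is open in the compact space of primes above $S_f$. So one $U$ works for all $\bar{w}$.

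Let $L$ be the fixed field of $U$. By Theorem \ref{thm:PT}(i), the class $\beta_0|_U$ comes from $\Sha^2(G_{L,S}(p),\bF_p)$. The image $\overline{H}$ of $H$ in $G_{L,S}(p)$ satisfies $d(\overline{H}) \leq \dim H^1(H,\bF_p) \leq r_2(L)$. By Proposition \ref{prop:sha} the class vanishes on $\overline{H}$, and hence $\beta = 0$.
\end{proof}

The following consequence is not needed later. It applies in particular to subgroups of $p$-decomposition type, and so gives the existence part of \cite{Iv2} Theorem 3.5 for finite $S$.

\begin{cor}
Let $F$ be any number field and $S \supseteq S_p \cup S_{\infty}$ a finite set of primes. Every infinite pro-$p$ Demushkin subgroup $H \subseteq G_{F,S}$ is contained in the decomposition group of a prime above $S_f$.
\end{cor}

\begin{proof}
As $H$ is a torsion-free pro-$p$ group, its fixed field is totally imaginary and contains $\mu_p$. By Lemma \ref{lm:notlocal} this field has infinite degree. After replacing $F$ by a large finite subfield of it, Theorem \ref{thm:hasse} shows that $H^2(H,\bF_p) \cong \bF_p$ has non-zero restriction to some $H \cap D_{\bar{w}}$. Restriction to a proper open subgroup of $H$ is zero, since corestriction is bijective and the index is divisible by $p$ (cf. \cite{Sh3} Proposition 1.3). Hence $H \cap D_{\bar{w}} = H$.
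\end{proof}

\section{Open homomorphisms to $G_{F,S}$}\label{sec:anab}

For homomorphisms $f,f'$ with the same target, defined on open subgroups of $G_{\bQ}$, write $f \sim f'$ if they agree on some open subgroup. For $g \in G_{\bQ}$ put $f^g(x) = f(gxg^{-1})$, and let
\[ \Stab(f) = \{ g \in G_{\bQ} \colon f^g \sim f \}. \]
This is a subgroup of $G_{\bQ}$. If the target of $f$ is abelian, it contains the domain of $f$ and is therefore open.

\begin{Def}
A Galois extension $M$ of a number field $F$ satisfies $(\ast)_p$ if
\begin{itemize}
\item[(a)] $M$ contains $\mu_p$, and $L_{S_p \cup S_{\infty}}(p) \subseteq M$ for every finite subextension $L$ of $M/F$,
\item[(b)] no open subgroup of $G_{M/F}$ is a quotient of the absolute Galois group of a finite extension of $\bQ_p$.
\end{itemize}
\end{Def}

If $S \supseteq S_p \cup S_{\infty}$, then $F_S$ contains $\Omega$, so $F_S/F$ satisfies $(\ast)_p$ by Lemma \ref{lm:notlocal}. We say that an embedding $j \colon M \to \Qb$ \emph{induces} $\varphi \colon G_K \to G_{M/F}$ if $x \circ j = j \circ \varphi(x)$ for all $x \in G_K$. In this case $j(F) \subseteq K$.

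\begin{thm}\label{thm:general}
Assume $\Sch_p$. Let $M/F$ satisfy $(\ast)_p$, let $K$ be a number field, and let $\varphi \colon G_K \to G_{M/F}$ be an open homomorphism. Suppose that $\Stab(\varphi)$ acts trivially on $\mu_p$, which is automatic for $p = 2$. Then $\varphi$ is induced by a unique embedding $M \to \Qb$.
\end{thm}

\subsection{Fields of definition}

\begin{lm}\label{lm:stab}
If $L$ is a totally imaginary number field, then $\Stab(\lambda_L) = G_L$.
\end{lm}

\begin{proof}
Write $\Stab(\lambda_L) = G_{L_0}$ with $L_0 \subseteq L$. The corestriction of $\lambda_L$ is a homomorphism $G_{L_0} \to \Delta_L$ which agrees with $[L:L_0]\lambda_L$ on an open subgroup, so it is open. By \eqref{eq:rank},
\[ [L_0:\bQ] \geq \rk \Delta_{L_0} \geq \rk \Delta_L > [L:\bQ]/2 . \]
Hence $L_0 = L$.
\end{proof}

Let $M/F$ satisfy $(\ast)_p$. Let $\cL$ be the directed set of finite Galois subextensions of $M/F$ which are totally imaginary and contain $\mu_p$. Their union is $M$. For $L \in \cL$, the map $\lambda_L$ factors through $G_{M/L}$, and $G_{M/F}$ acts on $\Delta_L$ by conjugation. As $\Delta_L$ is torsion-free, Lemma \ref{lm:stab} gives:
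\begin{equation}\label{eq:faithful}
\text{an element of $G_{M/F}$ which fixes an open subgroup of $\Delta_L$ pointwise lies in $G_{M/L}$.}
\end{equation}
If $L \subseteq L'$, then $\lambda_L$ restricted to $G_{L'}$ factors through $\lambda_{L'}$. So for an open homomorphism $\varphi \colon G_K \to G_{M/F}$, the groups $\Stab(\lambda_L\varphi)$ decrease as $L$ grows. Here $\lambda_L\varphi$ is defined on $\varphi^{-1}(G_{M/L})$.

\begin{lm}\label{lm:germs}
Let $\varphi \colon G_K \to G_{M/F}$ be open, and put $Z = \Stab(\varphi)$.
\begin{itemize}
\item[(i)] $Z = \bigcap_{L \in \cL} \Stab(\lambda_L\varphi)$.
\item[(ii)] $\Stab(\lambda_L\varphi) \cap G_K = \varphi^{-1}(G_{M/L})$ for all $L \in \cL$.
\item[(iii)] $\varphi$ extends to a homomorphism $\varphi_0$ on $G_{K_0}$, for some $K_0 \subseteq K$, with $\ker\varphi_0 = \Stab(\varphi_0) = Z$.
\end{itemize}
\end{lm}

\begin{proof}
(i): Clearly $Z$ is contained in the intersection. Let $g$ lie in the intersection, and let $x \in G_K \cap g^{-1}G_Kg$. Given $L$, choose an open normal subgroup $V \subseteq G_{\bQ}$ on which $\lambda_L\varphi$ and $\lambda_L\varphi^g$ are defined and equal. For $h \in V$ we get
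\[ \varphi(x) \cdot \lambda_L\varphi(h) = \lambda_L\varphi(xhx^{-1}) = \lambda_L\varphi^g(xhx^{-1}) = \varphi^g(x) \cdot \lambda_L\varphi(h). \]
By \eqref{eq:faithful}, $\varphi(x)$ and $\varphi^g(x)$ agree on $L$. As $L$ is arbitrary, $g \in Z$.

(ii): For $x \in G_K$ we have $(\lambda_L\varphi)^x = \varphi(x) \cdot \lambda_L\varphi$. Now use \eqref{eq:faithful}.

(iii): By (i) and (ii), $Z$ is closed and $Z \cap G_K = \ker\varphi$. For $x \in G_K$, the map $\varphi^x$ differs from $\varphi$ by an inner automorphism of the target, so $x^{-1}Zx = \Stab(\varphi^x) = Z$. Put $G_{K_0} = ZG_K$ and $\varphi_0(zx) = \varphi(x)$. Since $\varphi_0 \sim \varphi$, we have $\Stab(\varphi_0) = Z$.
\end{proof}

\subsection{Comparison of $\bZ_p$-extensions}

The following proposition is the second main ingredient of the proof.

\begin{prop}\label{prop:key}
Assume $\Sch_p$. Let $K$ and $F$ be number fields of degrees $n$ and $m$, both containing $\mu_p$, with $F$ totally imaginary. Put $S = S_p \cup S_{\infty}$ and $G = G_{F,S}(p)$. Let $\psi \colon G_K \to G$ be surjective, and $f = \lambda_F \circ \psi$. Let $\delta$ be the largest local degree over $\bQ_p$ of a prime of $K$ or $F$ above $p$. Let $e$ be the number of primes of $K$ above $p$ whose decomposition groups are not killed by $\psi$. Suppose that
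\begin{itemize}
\item[(i)] $\Stab(f) = G_K$,
\item[(ii)] $\delta + 2 \leq m/2$ and $9\delta n + em < m^2/4$.
\end{itemize}
Then $f \sim \lambda_F^g$ for some $g \in G_{\bQ}$.
\end{prop}

\begin{proof}
Write $\lambda = \lambda_F$ and $\Delta = \Delta_F$, and suppose that $f \not\sim \lambda^g$ for all $g$. For $t \geq 1$ put $A = \Delta/p^t\Delta$. Let $F'/F$ and $K'/K$ be the extensions with group $A$ cut out by $\lambda$ and $f$. All archimedean primes split in them, since $\Delta$ is torsion-free. The kernel $G'$ of $G \to A$ equals $G_{F',S}(p)$, and $\psi(G_{K'}) = G'$.

\medskip\noindent\emph{Step 1: a local inequality.} For each prime $v|p$ of $K$ fix a decomposition group $\cG_v \subseteq G_K$. Let $v'$ be the prime of $K'$ which it determines, and $n_v = [K_v:\bQ_p]$. Put
\[ H_v = \psi(\cG_v), \qquad H_v' = H_v \cap G', \qquad A_v = H_v/H_v' \subseteq A. \]
Then $H_v'$ is a quotient of $G_{K'_{v'}}$. As $\mu_p \subseteq K$, the space $H^1(G_{K'_{v'}},\bF_p)$ has dimension $n_v|A_v| + 2$, and the cup product on it is non-degenerate. In particular,
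\[ d(H_v') \leq n_v|A_v| + 2 \leq (\delta+2)|A| \leq r_2(F'). \]
So Theorem \ref{thm:hasse} applies to $H_v' \subseteq G'$.

Let $J_v \subseteq H_v'$ be the closed subgroup generated by the groups $H_v' \cap D_{\bar{w}}$, where $\bar{w}$ runs over the primes of $F_S(p)$ above $p$. It is normal in $H_v$. If $x \in H^1(H_v'/J_v,\bF_p)$ and $x' \in H^1(H_v',\bF_p)$, then $x \cup x'$ vanishes on every $H_v' \cap D_{\bar{w}}$, and hence it is zero in $H^2(H_v',\bF_p)$. The two spaces thus inflate to orthogonal subspaces of $H^1(G_{K'_{v'}},\bF_p)$, which gives
\begin{equation}\label{eq:isotropic}
d(H_v') + d(H_v'/J_v) \leq n_v|A_v| + 2 .
\end{equation}

For a character $\chi$ of $A$ let
\[ B_v = \{ x \in \Hom(H_v',\bC_p) \colon x(ghg^{-1}) = \chi(g)x(h) \text{ for all } g \in H_v,\ h \in H_v' \}, \]
and let $B_v^0 \subseteq B_v$ be the subspace of those $x$ which vanish on $J_v$. Put $b = \sum_v \dim B_v$ and $b^0 = \sum_v \dim B_v^0$. The average of $\dim B_v$ over all $\chi$ is $\dim \Hom(H_v',\bC_p)/|A_v| \leq d(H_v')/|A_v|$, and likewise for $B_v^0$ with $H_v'/J_v$. By \eqref{eq:isotropic} the average of $\dim B_v + \dim B_v^0$ is at most $n_v + 2$, and it is zero if $H_v = 1$. So the average of $b + b^0$ is at most $n + 2e$.

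\medskip\noindent\emph{Step 2: choice of $t$ and $\chi$.} Let $N$ be the Galois closure of $KF$ over $\bQ$. Consider the following subgroups of $\Delta$:
\[ (f^g - f)(G_N) \ \ (g \in G_{\bQ} \smallsetminus G_K), \qquad (\lambda^g - f)(G_N) \ \ (g \in G_{\bQ}), \qquad \lambda(D_{\bar{w}}) \ \ (\bar{w}|p). \]
There are finitely many of them, and they do not depend on $t$. They are non-zero: the first by (i), the second by our assumption, and the third because of the cyclotomic $\bZ_p$-extension. The proportion of characters of $\Delta/p^t\Delta$ which kill a given non-zero element of $\Delta$ tends to $0$ as $t \to \infty$. Since $b + b^0$ is a non-negative integer, Step 1 shows that for large $t$ there is a character $\chi$ which is non-trivial on all these subgroups and satisfies
\begin{equation}\label{eq:bb}
b + b^0 \leq n + 2e .
\end{equation}
We fix such $t$ and $\chi$.

Let $\rho = \Ind_{G_K}^{G_{\bQ}}(\chi \circ f)$, with coefficients in $\Qb$. Its restriction to $G_N$ is a sum of $n$ distinct characters, permuted transitively by $G_{\bQ}$. So $\rho$ is irreducible. One of these characters is $\chi \circ f$, which differs on $G_N$ from every $\chi \circ \lambda^g$. So $\rho$ is not a constituent of $\Ind_{G_F}^{G_{\bQ}}(\chi \circ \lambda)$.

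\medskip\noindent\emph{Step 3: a generic matrix.} We apply Lemma \ref{lm:cft} to $F'/F$ and to $K'/K$. Let $\cE_F \subseteq \cE$ be the $G_{\bQ}$-submodule generated by $E(F,\chi)$, and let $k$ be the field generated over $\Qb$ by $\Log(\cE_F)$. Put $r = m/2$. The space $X(F,\chi) \subseteq \bC_p^m$ is cut out by $r$ linear equations with coefficients in $k$. It therefore contains linearly independent elements $y_1, \dots, y_r$ with coordinates in $k$. We regard them as homomorphisms $G' \to \bC_p$.

For $K'/K$ choose the representatives $g_1, \dots, g_n$ in such a way that $\iota_i$ induces $v'$ whenever $\iota_i|_K$ induces $v$. Let $\eta_1, \dots, \eta_s$ be a basis of $E(K,\chi)$, so $s = r_1(K) + r_2(K) \geq n/2$. Put
\[ \Lambda = \big(\Log(g_i\eta_l)\big)_{l \leq s,\ i \leq n}. \]
By Frobenius reciprocity the $\eta_l$ correspond to $s$ linearly independent $G_{\bQ}$-maps $\rho \to \cE$. As $\rho$ is irreducible, their sum $\rho^s \to \cE$ is injective, so the elements $g_i\eta_l$ are linearly independent. Their span meets $\cE_F$ trivially, because $\cE_F$ is a quotient of a sum of copies of $\Ind_{G_F}^{G_{\bQ}}(\chi \circ \lambda)$. By Lemma \ref{lm:log}, the entries of $\Lambda$ are algebraically independent over $k$.

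The homomorphisms $y_l \circ \psi$ are linearly independent elements of $X(K,\chi)$. Their coordinate vectors span a subspace $W \subseteq \bC_p^n$ of dimension $r$ with $\Lambda W = 0$. Write $\bC_p^n = \bigoplus_v \bC_p^{n_v}$. By the choice of the $\iota_i$ there are linear maps $\beta_v \colon B_v \to \bC_p^{n_v}$ such that
\begin{equation}\label{eq:local}
\text{the $v$-component of the coordinate vector of $y_l \circ \psi$ is $\beta_v(y_l|_{H_v'})$.}
\end{equation}

\medskip\noindent\emph{Step 4: two counts of parameters.} By \eqref{eq:local}, $W$ lies in $\bigoplus_v \beta_v(B_v)$. This space has dimension $\leq b$, and it has a basis with at most $\delta b$ non-zero coordinates in total. With respect to this basis, a reduced echelon basis of $W$ has at most $r(b-r)$ entries other than $0$ and $1$. Lemma \ref{lm:count} gives
\begin{equation}\label{eq:first}
rs \leq \delta b + r(b-r).
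\end{equation}

For the second count we claim that, for each $h \in G' \cap D_{\bar{w}}$ with $\bar{w}|p$, the numbers $y_1(h), \dots, y_r(h)$ have transcendence degree $\leq \delta$ over $k$. By Step 2 there is $g \in D_{\bar{w}}$ with $\chi(g) \neq 1$. The commutator $ghg^{-1}h^{-1}$ lies in the inertia group of $\bar{w}$ in $G'$. So its image in $(G')^{\rm ab}$ is $\rec u$ for some $u \in (\cO_{F'} \otimes \bZ_p)^{\times}$ whose components away from $\bar{w}|_{F'}$ are $1$. Lemma \ref{lm:cft} for $F'/F$ yields
\[ (\chi(g) - 1)\, y_l(h) = y_l(\rec u) = \sum\nolimits_{j=1}^m a_{l,j}\, \ell_j(u), \]
where the $a_{l,j} \in k$ are the coordinates of $y_l$. Moreover $\ell_j(u) = 0$ unless the $j$-th embedding of $F$ induces $\bar{w}|_F$, and this happens for at most $\delta$ indices $j$. The claim follows.

The annihilator of $B_v^0$ in the dual of $B_v$ is spanned by evaluations at elements of the groups $H_v' \cap D_{\bar{w}}$. Choose a basis of it consisting of such evaluations, and complete it by $\dim B_v^0$ further linear forms to a basis of the dual of $B_v$. We use these forms as coordinates on $B_v$. By \eqref{eq:local}, the coordinate vectors of the $y_l \circ \psi$ are defined over the field generated over $k$ by
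\begin{itemize}
\item the matrix entries of the maps $\beta_v$, which are at most $\delta b$ in number,
\item the values $y_l(h)$ at the $b - b^0$ chosen elements $h$, of transcendence degree $\leq \delta b$ by the claim,
\item the $rb^0$ values of the further linear forms on the $y_l|_{H_v'}$.
\end{itemize}
Lemma \ref{lm:count} now gives
\begin{equation}\label{eq:second}
rs \leq 2\delta b + rb^0 .
\end{equation}

We add \eqref{eq:first} and \eqref{eq:second}, and use $2s \geq n$, \eqref{eq:bb} and $b \leq n + 2e \leq 3n$:
\[ rn \leq 3\delta b + r(b + b^0) - r^2 \leq 9\delta n + r(n + 2e) - r^2 . \]
As $r = m/2$, this says $m^2/4 \leq 9\delta n + em$, contrary to (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

We begin with existence. By Lemma \ref{lm:germs}(iii) we may assume that $\Stab(\varphi) = \ker\varphi$. After replacing $F$ by the fixed field of the image, which preserves $(\ast)_p$, we may also assume that $\varphi$ is surjective. Put $\Gamma = G_{M/F}$. For $L \in \cL$ let $K_L$ be the fixed field of $\varphi^{-1}(G_{M/L})$, so that $[K_L:K] = [L:F]$. By condition (a) we have a surjection
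\[ \psi_L \colon G_{K_L} \longrightarrow G_{M/L} \longrightarrow G_{L,S_p \cup S_{\infty}}(p). \]
We check that Proposition \ref{prop:key} applies to $\psi_L$ for all large $L$.

The groups $\varphi^{-1}(G_{M/L})$ decrease to $\ker\varphi$, which acts trivially on $\mu_p$. By compactness, $\mu_p \subseteq K_L$ for large $L$. In the same way, Lemma \ref{lm:germs}(i) shows that $\Stab(\lambda_L\varphi) \subseteq G_K$ for large $L$. Then $\Stab(\lambda_L\varphi) = G_{K_L}$ by Lemma \ref{lm:germs}(ii), which is hypothesis (i).

For hypothesis (ii) put $m = [L:\bQ]$ and $n = [K_L:\bQ]$. The ratio $n/m$ does not depend on $L$, and $m \to \infty$. So it suffices to prove $\delta = o(m)$ and $e = o(m)$. Let $v|p$ be a prime of $K$, let $\Gamma_v \subseteq \Gamma$ be the image of a decomposition group at $v$, and let $N_v(L)$ be the order of the image of $\Gamma_v$ in $G_{L/F}$. The field $K_L$ has $[L:F]/N_v(L)$ primes above $v$, each of degree $[K_v:\bQ_p]\,N_v(L)$ over $\bQ_p$. By condition (b), $\Gamma_v$ has infinite index in $\Gamma$, so $N_v(L) = o(m)$. The same argument applies to the decomposition groups in $\Gamma$ of the primes of $F$ above $p$. Hence $\delta = o(m)$. If $\Gamma_v$ is infinite, then $N_v(L) \to \infty$, and there are only $o(m)$ primes of $K_L$ above $v$. If $\Gamma_v$ is finite, then $\Gamma_v \cap G_{M/L} = 1$ for large $L$, and the primes above $v$ do not contribute to $e$. Hence $e = o(m)$.

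Proposition \ref{prop:key} therefore shows that the set
\[ T_L = \{ g \in G_{\bQ} \colon \lambda_L\varphi \sim \lambda_L^g \} \]
is non-empty for large $L$. It is closed, being a union of cosets $G_Lg$, and it decreases as $L$ grows. So there is an element $g$ which lies in all $T_L$.

Let $x \in G_K$. Choose a lift $\tilde{x} \in G_F$ of $\varphi(x)$, and put $z = \tilde{x}^{-1}gxg^{-1}$. For $L \in \cL$ and $h$ in a sufficiently small open subgroup of $G_{\bQ}$, we have
\[ \lambda_L(zhz^{-1}) = \varphi(x)^{-1} \cdot \lambda_L\varphi\big(x(g^{-1}hg)x^{-1}\big) = \lambda_L\varphi(g^{-1}hg) = \lambda_L(h). \]
By Lemma \ref{lm:stab}, $z$ fixes $L$. Thus $z$ fixes $M$, and $gxg^{-1}$ restricts to $\varphi(x)$ on $M$. This means that $j = g^{-1}|_M$ induces $\varphi$.

For uniqueness, let $\varphi$ be any open homomorphism induced by both $g^{-1}|_M$ and $g_1^{-1}|_M$. Then $\lambda_L^g \sim \lambda_L\varphi \sim \lambda_L^{g_1}$ for all $L \in \cL$. By Lemma \ref{lm:stab} the element $g_1g^{-1}$ fixes $M$, so the two embeddings coincide. \qed

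\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:isom}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $p = 2$ and $M = F_S$. Let $k$ be the function field of $X$, with an algebraic closure $\bar{k} \supseteq \Qb$ and absolute Galois group $G_k$. Put $K = k \cap \Qb$ and $\Pi = \ker(G_k \to G_K)$. Since $X$ is normal, $\pi_1(X)$ is a quotient of $G_k$. A morphism $X \to Y$ is the same as an embedding $F \to k$ which maps $\cO_{F,S}$ into $\cO(X)$. The associated class of homomorphisms consists of those induced by the extensions $F_S \to \bar{k}$ of this embedding. They are open, as $k$ is finitely generated.

Let $\varphi \colon G_k \to G_{F,S}$ be open. We claim that $\varphi(\Pi) = 1$. First, every homomorphism $G_k \to \bZ_p$ kills $\Pi$. To see this, choose a smooth geometrically connected $K$-variety $V$ with function field $k$. The inertia group of a prime divisor of $V$ is $\widehat{\bZ}(1)$, and the cyclotomic character of the residue field has open image. So the homomorphism is unramified in codimension one, and by purity it factors through $\pi_1(V)^{\rm ab}$. The kernel of $\pi_1(V)^{\rm ab} \to G_K^{\rm ab}$ is finite (\cite{KL} Theorem 1), which proves the assertion.

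Now let $L \in \cL$ and $U = \varphi^{-1}(G_{M/L})$. The assertion, applied to the fixed field of $U$, shows that $\lambda_L\varphi$ kills $\Pi \cap U$. For $x \in \Pi$ and $h \in U$ the commutator $xhx^{-1}h^{-1}$ lies in $\Pi \cap U$. So $\varphi(x)$ fixes $\lambda_L\varphi(U)$ pointwise, and $\varphi(x) \in G_{M/L}$ by \eqref{eq:faithful}. As $L$ is arbitrary, the claim follows.

By Theorem \ref{thm:general}, $\varphi$ is thus induced by a unique embedding $j \colon F_S \to \Qb$, and $j(F) \subseteq K$. The uniqueness shows that the map in Theorem \ref{thm:main} is injective.

For surjectivity, suppose that $\varphi$ factors through $\pi_1(X)$. We must show that $j(\cO_{F,S}) \subseteq \cO(X)$. Otherwise, as $X$ is normal, the valuation $\nu$ of some point of codimension one is negative on an element of $j(\cO_{F,S})$. Then $\nu \circ j$ defines a prime $w \in S_f$ of $F$. The extension $k \cdot j(F_S)$ of $k$ is unramified at $\nu$, so $w$ has finite ramification index in $F_S$. But if $a \in F$ generates a positive power of $w$, then $F_S$ contains all $2$-power roots of $a$. This is a contradiction.
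\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom}]
Let $\sigma \colon G_{K,T} \to G_{F,S}$ be an isomorphism, and $\varphi$ its composite with the projection $G_K \to G_{K,T}$. As $\sigma$ is injective, $\Stab(\varphi)$ is the stabilizer of this projection. If $p$ is odd, then $\lambda_{K(\mu_p)}$ factors through the projection, so $\Stab(\varphi) \subseteq G_{K(\mu_p)}$ by Lemma \ref{lm:stab}. Hence Theorem \ref{thm:general} applies for every $p$, and gives a unique embedding $j \colon F_S \to K_T$ inducing $\sigma$.

In particular $\mu_{p^{\infty}} \subseteq K_T$, so $T \supseteq S_p$ also when $p = 2$. The same argument therefore applies to $\sigma^{-1}$. By uniqueness the resulting embedding is inverse to $j$, and so $j(F) = K$. Finally, adjoining $p$-power roots as at the end of the previous proof shows that $S_f$ and $T_f$ are exactly the sets of finite primes which ramify in $F_S/F$ and $K_T/K$. So $j$ maps $S$ onto $T$.
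\end{proof}

\begin{rems}\label{rems:final}\mbox{}
\begin{itemize}
\item[1)] For $S \supseteq S_2 \cup S_{\infty}$, the maximal solvable subextension of $F_S/F$ contains $\Omega$ and satisfies $(\ast)_2$. So Theorem \ref{thm:general} also describes all open homomorphisms from $G_K$ to the maximal prosolvable quotient of $G_{F,S}$. Solvably closed extensions satisfy $(\ast)_2$ as well; for them the proof in \cite{OAI} needs no hypothesis on logarithms.
\item[2)] Condition (b) in $(\ast)_p$ cannot be dropped. For $F = \bQ(\sqrt{-1})$ the group $G_{F,S_2 \cup S_{\infty}}(2)$ is free pro-$2$ of rank $2$. Its automorphisms induce all of ${\rm GL}_2(\bZ_2)$ on the abelianization, while field automorphisms induce only two elements.
\item[3)] The prime $2$ is special because of \eqref{eq:isotropic}. If a $p$-adic field does not contain $\mu_p$, its maximal pro-$p$ Galois group is free, and the inequality is lost. One cannot simply adjoin $\mu_p$ to $K$, since this may destroy hypothesis (i) of Proposition \ref{prop:key}. We do not know whether the assumption on $\Stab(\varphi)$ in Theorem \ref{thm:general} can be removed for odd $p$.
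\end{itemize}
\end{rems}

\begin{thebibliography}{NSW}

\bibitem[CM]{CM} Calegari F., Mazur B.: \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu \textbf{8} (2009), 99--177.

\bibitem[Ho]{Ho} Hoshi Y.: \emph{Homomorphisms of global solvably closed Galois groups compatible with cyclotomic characters}, Tohoku Math. J. \textbf{77} (2025).

\bibitem[Iv1]{Iv1} Ivanov A.: \emph{On some anabelian properties of arithmetic curves}, arXiv:1309.2801, 2013.

\bibitem[Iv2]{Iv2} Ivanov A.: \emph{On a generalization of the Neukirch-Uchida theorem}, arXiv:1309.3046, 2013.

\bibitem[KL]{KL} Katz N., Lang S.: \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. \textbf{27} (1981), 285--319.

\bibitem[Ne]{Ne} Neukirch J.: \emph{Kennzeichnung der $p$-adischen und der endlichen algebraischen Zahlk\"orper}, Invent. Math. \textbf{6} (1969), 296--314.

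\bibitem[NSW]{NSW} Neukirch J., Schmidt A., Wingberg K.: \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[Ni]{Ni} Niblo G.: \emph{The singularity obstruction for group splittings}, Topology Appl. \textbf{119} (2002), 17--31.

\bibitem[OAI]{OAI} OpenAI: \emph{Open homomorphisms of global solvably closed Galois groups}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem[PT]{PT} Peterson J., Thom A.: \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem[RZ]{RZ} Ribes L., Zalesskii P.: \emph{Profinite groups}, second edition, Springer, 2010.

\bibitem[Sh1]{Sh1} Shimizu R.: \emph{The Neukirch-Uchida theorem with restricted ramification}, arXiv:2009.10431, 2020.

\bibitem[Sh2]{Sh2} Shimizu R.: \emph{Isomorphisms of Galois groups of number fields with restricted ramification}, arXiv:2107.04280, 2021.

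\bibitem[Sh3]{Sh3} Shimizu R.: \emph{The pro-$p$ anabelian geometry of number fields with a complex prime}, arXiv:2612.29355, 2026.

\bibitem[Ta]{Ta} Tamagawa A.: \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997), 135--194.

\bibitem[Uc1]{Uc1} Uchida K.: \emph{Isomorphisms of Galois groups}, J. Math. Soc. Japan \textbf{28} (1976), 617--620.

\bibitem[Uc2]{Uc2} Uchida K.: \emph{Homomorphisms of Galois groups of solvably closed Galois extensions}, J. Math. Soc. Japan \textbf{33} (1981), 595--604.

\bibitem[Wa]{Wa} Washington L.: \emph{Introduction to cyclotomic fields}, second edition, Springer, 1997.

\end{thebibliography}
\end{document}
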